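# A Mass Gap at the Black Hole Threshold of the Massless Scalar Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** In numerical simulations of a spherical massless scalar field, the black hole mass goes to zero continuously at the threshold of collapse. We prove that this fails on part of the threshold, for any finite degree of differentiability. For every $N$ there are asymptotically flat $C^N$ data that are the $C^N$ limit both of smooth dispersing data and of smooth data that form black holes with final Bondi mass bounded below. The limit data form a naked singularity. The main tool is a scale-invariant monotonicity formula for the field equations.

## I. Introduction

### A. Overview

Choptuik (1993) discovered the scaling law $M\propto(p-p_*)^\gamma$ for the black hole mass along one-parameter families of scalar field data. Gundlach, Hilditch and Martín-García (2025, Sec. III B) review the evidence and state the law on the whole space of data as
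$$M=Q\,H(P)\,P^\gamma ,\tag{1}$$
where $P$ and $Q$ are smooth and $H$ is the Heaviside function. For any $\gamma>0$ this makes $M$ continuous, so that the transition is of type II.

It has been unclear whether this holds for the final Bondi mass. Pürrer, Husa and Aichelburg (2005) saw the Bondi mass level off and conjectured that late infall leaves a gap. Crespo, de Oliveira and Winicour (2019) found no gap.

Rigorous results on the threshold are scarce. The naked singularities of Christodoulou (1994) come from data that are only $C^{1,\alpha}$, and Zheng (2026) shows that for small values of their parameter they are stable in that class. Reiterer and Trubowitz (2019) construct the Choptuik solution only to just outside the past light cone. Cicortas and Kehle (2024) construct smooth exteriors without an interior. The closest result is due to Cicortas and Rodnianski (2026). In 2+1 dimensions with $\Lambda<0$, they obtain locally naked singularities from $C^3$ data on a finite cone, at the threshold between non-collapse and trapping.

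We work in 3+1 dimensions and prescribe $h:=\partial_r(r\phi)$ on a complete outgoing cone from the centre. Let $\mathcal X_N$ be the space of $C^N$ functions on $[0,\infty)$ for which
$$\|h\|_N:=\sum_{j\le N}\sup\,(1+r)^{2+j}|\partial_r^jh|$$
is finite. These data have finite mass and no trapped spheres. From now on $M$ denotes the final Bondi mass.

**Theorem.** *For every $N\ge2$ there are $M_0>0$, $h_*\in\mathcal X_N$, and sequences of $C^\infty$ data $h_n\to h_*$ and $\hat h_n\to h_*$ in $\mathcal X_N$, with the following properties.*

1. *Each $h_n$ disperses. Its development is globally regular, has no trapped spheres, and is flat to the future of a light cone.*
2. *Each $\hat h_n$ forms a black hole with $M\ge M_0$.*
3. *$h_*$ forms a naked singularity. Its development has no trapped spheres, unbounded curvature at the centre, and an incomplete future null infinity.*

Hence (1) cannot hold near $h_*$ with any continuous $P$, $Q$ and any $\gamma>0$. Section V also gives a smooth one-parameter family along which $M$ does not tend to zero at $p_*$.

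The mechanism is accretion. Just after the singular time, weak radiation arrives at all scales, with wavelength a small fixed fraction of the scale. By itself it passes through the centre and disperses. A black hole born at an arbitrarily small scale absorbs it and grows to a fixed size. The radiation is compatible with $C^N$ data because it has been amplified by a nearly maximal blue-shift.

### B. Plan and methods

Section II contains the general estimates. Section III constructs $h_n$, Section IV constructs $\hat h_n$, and Section V takes the limit.

Prescribing $\phi$ at the centre, and solving backwards so that the blue-shift becomes a red-shift, are ideas used by Cicortas and Rodnianski (2026). The blue-shift itself goes back to Christodoulou (1999); see also Li (2025). Lemma 7 is a variant of the collapse criterion of Christodoulou (1991). A maximum principle related to that of Lemma 2 appears in Dafermos and Rodnianski (2005). To our knowledge, the monotonicity formula (5) is new.

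### C. Notation

We normalise $\phi$ so that $R_{ab}=2\nabla_a\phi\nabla_b\phi$, and use double null coordinates with area radius $r$ and Kodama mass $m$. Lines of constant $u$ are *cones*, lines of constant $v$ are *rays*, and $\Gamma$ is the centre. Integrals along cones and rays are taken with the measure $|d\ln r|$ unless another is shown. The measure of a segment is its *width* on a cone and its *length* on a ray.

Parameters are fixed in the order $N,\epsilon,k,\Delta,A,T,w_0,\omega,w_1$. Constants $c,C>0$ never depend on the index $n$. They depend on $\omega$ only where this is stated or written as $C(\omega)$.

## II. Theory

### A. Field equations

We always have $r_u<0$. In the untrapped region $r_v>0$, define
$$\alpha:=-\frac{r_u}{r},\quad \beta:=\frac{r_v}{r},\quad D_+:=\frac1\beta\partial_v,\quad D_-:=-\frac1\alpha\partial_u,$$
$$\theta:=D_+\phi,\quad \zeta:=D_-\phi,\quad h=\phi+\theta,\quad \kappa:=\frac1{1-2m/r},\quad b:=\kappa-1\ge0 .$$
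The field equations (see, for example, Luk and Oh 2015) become
$$\begin{aligned}D_+\kappa&=\kappa(\theta^2-b), & D_+\zeta&=-b\zeta-\theta, & D_+\ln\alpha&=b-1,\\ D_-\kappa&=\kappa(\zeta^2-b), & D_-\theta&=-b\theta-\zeta, & D_-\ln\beta&=b-1.\end{aligned}\tag{2}$$
In particular $D_-h=-b(h-\phi)$ and $D_-\ln r_v=b$, so $b$ is the blue-shift rate along a ray. The system is symmetric under $(u,v)\mapsto(-v,-u)$.

With $\delta_\pm X:=D_\pm X+(b-1)X$ we have
$$-\partial_u(X\beta)=\alpha\beta\,\delta_-X,\qquad \partial_v(Y\alpha)=\alpha\beta\,\delta_+Y.$$
A rectangle $[u_0,u_1]\times[v_1,v_2]$ has *early*, *late*, *inner* and *outer* sides $u=u_0$, $u=u_1$, $v=v_1$ and $v=v_2$. Its corners are ${\rm E}=(u_0,v_2)$, ${\rm W}=(u_1,v_1)$, ${\rm N}=(u_1,v_2)$ and ${\rm S}=(u_0,v_1)$. Integration gives
$$\int_{\rm early}X-\int_{\rm late}X+\int_{\rm outer}Y-\int_{\rm inner}Y=\iint(\delta_-X+\delta_+Y)\,\alpha\beta\,du\,dv.\tag{3}$$

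### B. A monotonicity formula

Let $f:=b-\ln(\kappa/2)$. This function is convex and increasing in $\kappa\ge1$, with $f=1$ at $\kappa=2$. Hence
$$f\ge\ln2,\qquad f-1\ge\tfrac12(b-1).\tag{4}$$
From (2),
$$\delta_-f+\delta_+f=b(\theta^2+\zeta^2-2b)+2(b-1)f,$$
$$\delta_-(\theta^2-b)=\delta_+(\zeta^2-b)=2b-\kappa(\theta^2+\zeta^2)-2\theta\zeta.$$
Set $\mathcal E_+:=f+\frac12(\theta^2-b)$ and $\mathcal E_-:=f+\frac12(\zeta^2-b)$. Both are at least $\frac12$, and
$$\delta_-\mathcal E_++\delta_+\mathcal E_-=-(\theta+\zeta)^2-2(\kappa-2)\ln\frac\kappa2\le0.\tag{5}$$
Equality requires $\theta=-\zeta$ and $2m/r=\frac12$, the state that the critical solution of Roberts (1989) approaches at its null singularity. A second consequence of (2) is
$$\delta_-\left(\tfrac12\theta^2+\phi\theta\right)+\delta_+\left(\tfrac12(\kappa+1)\right)=-1-\phi(\theta+\zeta).\tag{6}$$

**Lemma 1.** *Suppose $|\phi|,|\theta|,|\zeta|\le L$ and $\kappa\le K:=1+L^2$ in an untrapped rectangle, with $L\ge1$. Let $E:=\int_{\rm late}f$, and let $w$ denote widths. Then*

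*(a) $\displaystyle\int_{\rm early}f+\int_{\rm outer}f\le E+\int_{\rm inner}f+2\ln K$;*

*(b) $\displaystyle w_{\rm early}\le K^4w_{\rm late}\exp\Big(5E+2\int_{\rm inner}(f-1)\Big)$;*

*(c) $r_{\rm E}\le C(L)\max(r_{\rm N},r_{\rm S})$.*

*Proof.* Insert (5) in (3). The terms $\theta^2-b=D_+\ln\kappa$ and $\zeta^2-b=D_-\ln\kappa$ integrate to $\ln(\kappa_{\rm E}\kappa_{\rm W}/\kappa_{\rm N}\kappa_{\rm S})\ge-2\ln K$. This gives (a).

By (2) and (4), $\int_{\rm outer}f$ is at least the outer length plus $\frac12\ln(\beta_{\rm E}/\beta_{\rm N})$. The outer length is at least the inner length minus $w_{\rm late}$, and $w_{\rm late}\le E/\ln2$. So (a) bounds $\beta_{\rm E}/\beta_{\rm N}$ by the factor multiplying $w_{\rm late}$ in (b). Apply this with each ray of the rectangle as the outer side, and integrate in $v$.

For (c), add $e:=1/(2L^2)$ times (6) to (5). The resulting densities satisfy $\frac14\le X,Y\le CL^2$, and
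$$\delta_-X+\delta_+Y\le-e+\tfrac14e^2L^2\le-\tfrac12e .$$
For $\sigma=cL^{-4}$ it follows that $\delta_-(r^\sigma X)+\delta_+(r^\sigma Y)\le0$. Then (3) gives $r_{\rm E}^\sigma\le CL^2(r_{\rm N}^\sigma+r_{\rm S}^\sigma)$. ∎

### C. Data on the central worldline

Let $u=v=t$ on $\Gamma$, where $t$ is proper time.

**Lemma 2.** *For every smooth $F$ there is a unique smooth untrapped solution on $u\le v$ with $\phi|_\Gamma=F$. Its value at $(u,v)$ depends only on $F|_{[u,v]}$. If $L$ is the oscillation of this restriction, then $\phi$ and $h$ lie in its range, $|\theta|,|\zeta|\le L$, and $b\le L^2$.*

*If $|F'|\le A$ on a unit interval, with $A$ small, then on the corresponding triangle*
$$h=F(v)+O(A^3),\qquad r_v=\tfrac12+O(A^2),\tag{7}$$
*and all derivatives are bounded in terms of those of $F$.*

*Proof.* We use the formulation of Christodoulou (1986), with the $u$-integrals starting on $\Gamma$. Given $(h,r_v)$, set
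$$r=\int_u^v r_v\,dv',\qquad \phi=\frac1r\int_u^vhr_v\,dv',\qquad G=\exp\int_u^v\theta^2\beta\,dv',$$
$$\frac1\kappa=\frac1{rG}\int_u^vGr_v\,dv',\qquad b\alpha=\Big(1-\frac1\kappa\Big)\frac G{2r}.$$
The equations to be solved are
$$h=F(v)-\int_u^vb\alpha\theta\,du',\qquad 2r_v=\exp\int_u^vb\alpha\,du'.$$
Substitute $v'=u+s(v-u)$. Since $\theta$ vanishes on $\Gamma$, one sees that $b\alpha$ is $C^j$ whenever $(h,r_v)$ is, for $j\ge1$. Moreover, $b\alpha$ vanishes on $\Gamma$ and is quadratically small in the derivatives of $h$. For small $A$ the equations therefore define a contraction in $C^1$, and (7) follows. Each higher derivative obeys a linear estimate with the same small coefficient. By scaling, this solves the problem near $\Gamma$ for any $F$.

On a cone, $\phi$ is an average of $h$. On a ray, $D_-h=-b(h-\phi)$ makes $h$ a convex combination of values of $\phi$ and of $F(v)$, with positive weight on $F(v)$. Thus $h$ and $\phi$ stay in the range of $F$, and by symmetry so does $\phi+\zeta$. The equation for $D_+\kappa$ then gives $b\le L^2$.

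Away from $\Gamma$, Lemma 1(c) bounds $r$. Then (2) bounds $r_v$ and $|r_u|$ above and below. The metric stays nondegenerate and $d\phi$ stays bounded, so the solution continues. ∎

### D. Higher derivatives

Let $Q_j:=r^j\partial_r^jh$, with the derivatives taken along cones. The commutator is
$$D_-D_+-D_+D_-=(1-b)(D_+-D_-).$$
We also have $D_+\theta=Q_1-\theta$ and $Q_{j+1}=(D_+-j)Q_j$. Induction on $j$ gives
$$D_-Q_j=\big(j-(j+1)b\big)Q_j+P_j(b,\theta,Q_1,\dots,Q_{j-1}).\tag{8}$$
Here $P_1=\theta(3b-\kappa\theta^2)$, and each $P_j$ is a polynomial vanishing to second order at the origin. Fix $\epsilon:=1/(4N+8)$.

**Lemma 3.** *Suppose that $\theta$ and $b$ are bounded on a segment of a ray, and that every subsegment of length $\ell$ has $\int b\ge(1-2\epsilon)\ell-C$. Then $Q_1,\dots,Q_{N+1}$ are bounded on the segment in terms of their values at its late end, independently of its length.*

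*Proof.* For $j\le N+1$ we have $j-(j+1)(1-2\epsilon)\le-\frac12$. The integrating factor of (8) therefore decays exponentially towards the past. Induct on $j$. ∎

## III. The dispersing solutions

### A. The central profile

We use the following result of Christodoulou (1994). For $0<k^2<1$, the solution with $F=\pm k\ln(-t)$ is self-similar and reaches the past light cone $v=0$. The quantities $r/|u|$ and $\kappa$ depend only on $v/u$. As $v/u\to0$, the first has a finite limit and the second tends to $1+k^2$.

Take $k^2=1-\epsilon/2$. Let $q(\tau)$ be a smooth function of period $2\Delta$ that vanishes near $\tau=0$. For each integer $l$, let $q'=(-1)^lk$ on $[l\Delta+1,(l+1)\Delta-1]$. Join these pieces by a fixed corner with $|q'|\le k$, independent of $\Delta$ and, up to sign, of $l$. Then $0\le q\le k\Delta$.

For large even $n$ put $\lambda:=e^{-n\Delta}$, and define
$$F_n(t):=\begin{cases}q(-\ln(-t)),&t\le-\lambda,\\ 0,&|t|\le\lambda,\\ A\,\chi(t/\lambda)\,\chi(1/t)\sin(\omega\ln t),&t\ge\lambda.\end{cases}$$
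The cutoff $\chi$ rises smoothly from $0$ on $(0,1]$ to $1$ on $[2,\infty)$. The amplitude $A$ is a small absolute constant, and $\omega$ is large.

We call the solution given by Lemma 2 the *reference solution*, and let $h_n$ be its data on $u=-1$. It is flat for $u\ge1$, which proves part 1 of the theorem. For large $\Delta$, Lemma 1 applies to it with $L=\Delta$.

Put $s(u):=r(u,0)$, $\rho(v):=r(-\lambda,v)$ and $\eta:=8A^2$. For $u\ge-\lambda$ we have $b\le4A^2$. For $v\ge\lambda$, use (7) on triangles of size $v/\omega$ and then $D_-\ln r_v=b$. This gives $\frac12\le r_v\le C(\omega r/v)^{4A^2}$ on $u=-\lambda$. Integrating,
$$\tfrac12(v+\lambda)\le\rho(v)\le C\omega^\eta v\qquad(v\ge\lambda).\tag{9}$$

The *core* is the region $v-u\le c(\omega)\max(|v|,\lambda)$. By Lemma 2 and scaling, every $Q_j$ is bounded there uniformly in $n$.

### B. The blue-shift

**Proposition 4.** *For $\Delta$ sufficiently large, the following hold.*

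*(a) For $u\le-\lambda$ we have $|u|/2\le s(u)\le C|u|$. Every segment of this part of the ray $v=0$, of length $\ell$, has*
$$\int b\ge(1-\epsilon)\ell-C,\qquad \int(b-1)\le2\int(f-1)\le C-c\ell .$$

*(b) For $v\ge\lambda$ and $u\le-\lambda$ we have $r(u,v)\le C\max(|u|,\rho(v))$. If $|u|\ge\rho(v)$, the interval $[0,v]$ has width at most $C(\rho(v)/|u|)^c$ on the cone $u$.*

*(c) On every ray $v\le2$, every segment outside the core, of length $\ell$, has $\int b\ge(1-\epsilon)\ell-C(\omega)$.*

*Proof.* Write $t(\tau):=-e^{-\tau}$. For $l\le n-1$ put
$$u_l:=t((l+1)\Delta-2),\qquad v_l:=t((l+1)\Delta-1),\qquad u_l':=t(l\Delta+1).$$
The solution is exactly self-similar for $u\ge u_l'$, $v\le v_l$. Let $E_l(v)$ be the integral of $f$ on the cone $u_l$ from $v_l$ to $v$. Until $\Delta$ is fixed, $C_k$ and $c_k$ denote constants independent of $\Delta$, and $o(\cdot)$ refers to $\Delta\to\infty$. We claim that
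$$E_l(v)\le E_*:=C_k+2\ln K=O(\ln\Delta)\qquad(v_l\le v\le\lambda).\tag{10}$$

For $l=n-1$ the segment lies in a fixed solution, up to scaling, so (10) holds. Assume (10) for some $l$. Consider the cones $u=t((l+1)\Delta-\sigma)$ between $u_l$ and $u_l'$. On the ray $v_l$, the ratio $r/|u|$ is bounded above and below, and $f\to f_*:=f(1+k^2)<1$ as $\sigma\to\infty$. By Lemma 1(b), the width of $[v_l,v]$ is at most $\Delta^{C_k}e^{-c_k\sigma}$.

For $\sigma\ge\sqrt\Delta$ this width is below $\Delta^{-3}$. Since $|D_+\ln\kappa|\le\Delta^2$, we then have
$$\kappa=1+k^2+o(1)\quad\text{on }[v_l,v].\tag{11}$$

Now let $v':=t(l\Delta+2)$. By (11) and self-similarity, the integral of $f$ over $[v',v]$ on the cone $u_l'$ is at most $C_k$, independently of $E_*$. Apply Lemma 1(a) to the rectangle $[u_{l-1},u_l']\times[v',v]$. Its inner side, and the segment $[v_{l-1},v']$ of the cone $u_{l-1}$, depend only on the fixed corner of $q$. This proves (10) for $l-1$. It also bounds by $E_*$ the integral of $f$ along the ray $v$ from $u_{l-1}$ to $u_l'$.

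By (4) and (10), $\ln r(u_l,v)=-(l+1)\Delta+O(\ln\Delta)$. So the ray $v$ has length $\Delta+o(\Delta)$ between $u_{l-1}$ and $u_l$. On this segment, (11) gives $\int b\ge(k^2-o(1))\Delta$. Lemma 1(a) on $[u_l',u_l]\times[v_l,v]$, together with the corner bound, gives $\int f\le(f_*+o(1))\Delta$. Now fix $\Delta$ large and sum over periods. This proves (a).

It also proves (c) for $v\le\lambda$. Indeed, take the largest $l\le n-1$ with $v_l\le v$. Between $u_l$ and the core, the ray has length at most $C(\omega)$.

For (b), apply Lemma 1(c) to $[u,-\lambda]\times[0,v]$. In particular, $[0,v]$ has bounded width on the cone $u=-\rho(v)$. Lemma 1(b), with inner side $v=0$, and part (a) then give the decay of the width.

Finally let $\lambda\le v\le2$. By (9) and (b), the ray has length at most $C(\omega)$ between the core and $u=-\rho(v)$. At earlier times, $b$ and $\ln\alpha$ differ from their values on $v=0$ by at most $C(\rho/|u|)^c$. This is integrable in $\ln s$, so (c) follows from (a). ∎

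### C. Regularity of the initial data

**Lemma 5.** *For $j\le N+1$ we have $(1+r)^{3+j}|\partial_r^jh_n|\le C(\omega)$. Moreover, $r(-1,v)-r(1,v)\le C(\omega)$ for $v\ge2$.*

*Proof.* Constants here may depend on $\omega$. By Lemma 3 and Proposition 4(c), $Q_1,\dots,Q_{N+1}$ are bounded on all rays $v\le2$. The data near $r=0$ do not depend on $n$. It remains to treat $v\ge2$ and $|u|\le1$.

Let $W(v):=\ln[r(-1,v)/r(1,v)]$. By (9) and Proposition 4(b), $W(2)$ is bounded. Apply Lemma 1(b) with $u$ and $v$ exchanged, using $f=\ln2$ on the flat cone $u=1$. As $2(1-\ln2)>3/5$, we get $W=O(v^{-3/5})$.

Since $h=0$ on $u=1$, it follows that $h$, $\phi$ and $\theta$ are $O(v^{-3/5})$. Hence $m$ is bounded and $b=O(1/v)$. Then $D_+\ln|r_u|=b$ bounds $r(-1,v)-r(1,v)$, so that $W=O(1/v)$.

Now $D_-h=-b\theta$ gives $h=O(v^{-13/5})$. Therefore $r\phi$ is bounded and $\theta=O(1/v)$. Using this in $D_-h=-b\theta$ and inductively in (8), we obtain $h,Q_j=O(v^{-3})$. ∎

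### D. The incoming radiation

Write ${\rm Var}$ for the variance on a segment of a cone, with respect to normalised $dr$.

**Lemma 6.** *Let $I=[v_1,v_2]\subset[4\lambda,\frac12]$ be a period of $\sin(\omega\ln v)$ that starts at a zero. Let $\lambda\le-u\le C_1\rho(v_1)$. For large $\omega$, on the cone $u$,*
$${\rm width}(I)\le C\omega^{-1/2},\qquad {\rm Var}_I(h)\ge c\,\omega^{-2\eta}.$$
*The constants may depend on $C_1$.*

*Proof.* Start on the cone $u_*:=v_1-(v_2-v_1)$, where (7) applies after rescaling and $I$ has width $w<1$. Let subscripts $1$ and $2$ denote values on the rays $v_1$ and $v_2$. Put $y:=\ln[r_1/r_1(u_*)]$ and $g:=\int b_1\,dy$.

For $u\ge-\lambda$ we have $|\theta|\le2A$ and $b\le4A^2$. Hence
$$\partial_yw=\alpha_2/\alpha_1-1\le e^{-(1-4A^2)w}-1,$$
which gives $w=O(e^{-(1-4A^2)y})$. Across $I$, the quantities $\phi$, $b$ and $\ln\alpha$ vary by $O(Aw)$, $O(A^2w)$ and $O(w)$. Therefore
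$$\partial_y\big[e^g(h-h_1)\big]=O(A^3e^gw),\qquad \partial_y\ln(r_v/r_{v,1})=O(A^2w).\tag{12}$$
Both right-hand sides are integrable, because $g\le4A^2y$. On $u=-\lambda$ we obtain
$$e^g(h-h_1)=F_n(v)+O(A^3),\qquad r_v/r_{v,1}=1+O(A^2).$$
By (9), $\ln\omega-C\le y\le(1+\eta)\ln\omega+C$ there. Thus $e^g\le C\omega^\eta$ and $w\le C\omega^{-1/2}$.

By Proposition 4(b), the remaining range of $y$ is bounded independently of $\omega$. On this range (12) holds with constants depending on $\Delta$, and $e^g$ and $w$ grow by bounded factors. The additional errors are $O(\omega^{\eta-1/2})$, which is negligible. Finally, $F_n\ge A/2$ on a fixed fraction of $I$, and $F_n\le-A/2$ on another. ∎

## IV. The black hole solutions

### A. Seeds and accretion

We use two standard facts. The development continues away from the centre as long as $r$ stays bounded above and away from zero (Kommemi 2013). A marginally trapped sphere implies a black hole and a complete future null infinity (Dafermos 2005).

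Let $R(v)$ be the radius of the first marginally trapped sphere on the ray $v$. For two rays $v_1<v_2$, put $[m](u):=m(u,v_2)-m(u,v_1)$. In the untrapped region, $m$ increases with $v$ and decreases with $u$.

Suppose the ray $v_1$ has such a sphere, at $u=u_1$. The untrapped part of $\{u\le u_1,\ v\ge v_1\}$ has $r\ge R(v_1)$. By the Raychaudhuri equation and the continuation criterion, the ray $v_2$ has a first marginally trapped sphere at some $u_2\le u_1$. Monotonicity of $m$ then gives
$$R(v_2)\ge R(v_1)+2[m](u_2),\qquad M\ge\tfrac12R(v_2).\tag{13}$$

**Lemma 7.** *Let an untrapped segment $[v_1,v_2]$ of a cone have outer radius $r_2$ and radial extent $d<r_2/3$. Suppose that the ray $v_1$ reaches a regular centre, and that $2[m]\ge d\,(\ln(r_2/d)+3)$ on this cone. Then $R(v_2)\ge3d$.*

*Proof.* For $X:=r\theta^2/\kappa$ we have $X\beta=2m_v$ and
$$\delta_-X=\frac r\kappa\big(1-(1+\theta\zeta)^2\big)\le r.$$
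Follow the segment to the future while it is untrapped and $r(u,v_2)\ge2d$. Since $r_v$ decreases with $u$, the whole segment has $r\ge d$. By (3), the loss of $2[m]$ is at most $\iint r\alpha\beta\,du\,dv\le d\ln(r_2/d)$. Hence $r(u,v_2)\ge2[m]\ge3d$ throughout. The ray $v_2$ must therefore become marginally trapped, at a radius of at least $3d$. ∎

**Lemma 8.** *There is an absolute constant $a$ with the following property. Let an untrapped rectangle have $r\ge R$, where $R\le1$. On its early side, let $1\le r\le2$ and $|\theta|,\kappa\le C_0$, and let $d$ be the radial extent of that side. Then on every cone of the rectangle,*
$$2[m]\ge\frac d{C_0}\Big(\sqrt{{\rm Var}\,\theta_0}-CR^{-a}d^{1/2}\Big)_+^2 .$$
*Here a subscript $0$ denotes the early side, and $C$ depends only on $C_0$.*

*Proof.* Write $\lesssim$ for an inequality up to a factor $C(C_0)R^{-a}$, with $a$ increased finitely many times. We may assume that $d$ is small compared with the inverse of such a factor. Choose $v=r$ on the early side, and put $J:=\int\zeta^2\alpha\,du$. By (2),
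$$0<r_v\le\kappa r_v=\kappa_0e^{-J}\le C_0 .$$
Rays have length at most $\ln(2/R)$. By Cauchy–Schwarz,
$$\int e^{-J/4}|\phi_u|\,du\le\Big(\int e^{-J/2}dJ\Big)^{1/2}\Big(\int\alpha\,du\Big)^{1/2}\lesssim1.\tag{14}$$
The wave equation gives $r\phi_v=\theta_0-Z$, where $Z:=\int r_v\phi_u\,du$. Thus $|\phi_v|\lesssim1$. Also $\kappa\beta\lesssim1$, and so $|\partial_v\ln\alpha|\lesssim1$.

From $\partial_v(\zeta^2\alpha)=-(\kappa\beta\zeta^2+2\phi_v\zeta)\alpha$ we get $|J_v|\lesssim1+J$. Hence $|\partial_v(\kappa r_v)|\lesssim1$. Differentiating the identity
$$rr_v=v+\int\kappa r_v\,r_u\,du$$
in $v$, and using $r_{uv}=b\beta r_u$, then gives $|r_{vv}|\lesssim1$.

Compare two rays, one of them primed. We have $J\ge J'/2-1$, so
$$|r_v-r_v'|\lesssim\min(d,e^{-J'/2})\le d^{1/2}e^{-J'/4}.$$
From $\phi_{uv}=\alpha\phi_v-\beta\phi_u$ we get $|\phi_u-\phi_u'|\lesssim d(|\phi_u|+\alpha)$. With (14), these estimates give $|Z-Z'|\lesssim d^{1/2}$. The lemma follows by integrating
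$$2m_v=\frac{(\theta_0-Z)^2}{\kappa r_v}\ge\frac{(\theta_0-Z)^2}{C_0}.\qquad∎$$

We now fix $A$ small enough that also $(2a+1)\eta<\frac14$.

### B. Inserting a seed

We perturb the reference solution in a thin layer outside the ray $v=0$ and solve backwards. At regular intervals we restore the reference data beyond the layer. Hats denote the perturbed solution, and $b_0$ is the value of $b$ on $v=0$. Put $x:=\ln(r/s(u))$ and $y:=\ln s(u)$.

Let $U_i:=-e^{-iT}$ for $0\le i\le i_*$, where $i_*$ is the largest index with $|U_{i_*}|\ge\omega\lambda$. Then $i_*\to\infty$ as $n\to\infty$. By Proposition 4(a), we can fix $T$ so that $\exp\int(b_0-1)\,dy\le\frac1{16}$ between consecutive cones.

The *window* on $U_i$ is the set of reference rays with $0\le x\le w_0$ there. Perturbed points will be labelled by reference values of $v$. On a window, define
$$\mathcal D:=\int\big(|\hat\beta-\beta|+\beta|\hat h-h|\big)\,dv .$$

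*The seed.* On $U_{i_*}$, keep $\hat\beta=\beta$ and modify $h$ smoothly in $w_0^2\le x\le2w_0^2$. Let $\hat h=B$ on the middle half of this interval and $|\hat h|\le B$ throughout, where
$$B:=\Delta+1+C_2\sqrt{\ln(1/w_0)}.$$
For small $w_0$ we have $|\hat\phi|\le\Delta+1$ and $\hat\kappa\le2K$ on the seed. Since $2[m]=\int\hat\theta^2\hat\kappa^{-1}dr$, Lemma 7 applies if $C_2=C_2(\Delta)$ is large. Just outside the seed, therefore,
$$R\ge cw_0^2|U_{i_*}|.\tag{15}$$
Also $\mathcal D\le2Bw_0^2$.

*One backward step.* Suppose that data are given on the window of $U_{i+1}$, with $|\hat h|\le B$ and $\mathcal D\le2Bw_0^2$. Suppose also that $\hat h=h$ and $\hat\beta=\beta$ on the rays with $x\ge w_0/4$. Solve the characteristic problem back to $U_i$, with the reference data on $v=0$.

The averaging argument of Lemma 2 gives $|\hat\phi|,|\hat h|\le B$, and hence $\hat b\le4B^2$. Let $C_B$ denote constants polynomial in $B$. Any product $C_Bw_0$ tends to zero with $w_0$. While the widths are $O(w_0)$, both solutions satisfy
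$$\partial_y\ln\beta=b_0-1+O(C_Bw_0).$$
By Proposition 4(a), for small $w_0$ the widths remain $O(w_0)$ and the solution exists in the whole rectangle. The reference width shrinks by at least a factor of 8.

On each cone, $\phi$, $\kappa$ and $\ln\alpha$ obey ordinary differential equations in $v$, with the same initial values in both solutions. Their differences are therefore $O(C_B\mathcal D)$. Along rays, (2) then gives
$$\begin{aligned}\partial_y|\hat\beta-\beta|&\le(b_0-1+C_Bw_0)|\hat\beta-\beta|+C_B\beta\mathcal D,\\ \partial_y|\hat h-h|&\le C_B\mathcal D.\end{aligned}\tag{16}$$
Hence $\partial_y\mathcal D\le(b_0-1+C_Bw_0)\mathcal D$. For small $w_0$, the step reduces $\mathcal D$ by at least a factor of 8.

*Restoring the reference data.* Take the ray that had $x=0.8w_0$ on $U_{i+1}$, and let $x_1$ and $\hat x_1$ be its positions on $U_i$ in the two solutions. Keep the evolved data up to $\hat x_1$. At $\hat x_1+\sigma$, for $\sigma\ge0$, prescribe
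$$\psi(\sigma/w_1)\,\hat h(\hat x_1+\sigma)+\big(1-\psi(\sigma/w_1)\big)\,h(x_1+\sigma),$$
where the smooth cutoff $\psi$ falls from 1 near zero to 0 on $[1,\infty)$. Label this point by the reference ray at $x_1+\sigma$, so that $\hat\beta=\beta$ there. The data are smooth functions of $r$, although the labelling is only Lipschitz.

For small $w_1$, the mixing zone $0\le\sigma\le w_1$ lies inside the evolved window. Its rays started the step with $\hat h=h$ and $\hat\beta=\beta$. By (16), $|\hat h-h|+|\hat\beta/\beta-1|\le C\mathcal D_{i+1}$ on them, where $\mathcal D_{i+1}$ is the value at the start of the step. As $|Q_1|\le C(\omega)$, the mixing zone contributes at most $C(\omega)w_1\mathcal D_{i+1}$ to the new value of $\mathcal D$. Taking $w_1$ small gives
$$\mathcal D_i\le\mathcal D_{i+1}/4.\tag{17}$$
The hypotheses of the backward step now hold on $U_i$.

On $U_0=-1$, use the same prescription for all $\sigma\ge0$, and keep $h_n$ for $r\le s(-1)$. This defines smooth data $\hat h_n$. By uniqueness and induction on $i$, their development contains each cone $U_i$ with the constructed data, out to the ray labelled by $x=0.8w_0$.

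**Lemma 9.** *The data $\hat h_n$ obey the weighted bounds of Lemma 5, and $\|\hat h_n-h_n\|_N\to0$.*

*Proof.* A ray enters the window carrying reference data, seed data or mixed data. In the first two cases $Q_1,\dots,Q_{N+1}$ are bounded uniformly in $n$. In the third they are bounded too, because a mixture involves only reference data and data evolved from them for one step.

Afterwards the ray stays within width $O(w_0)$ of $v=0$. There $\hat b$ and $\ln\hat\alpha$ differ from their values on $v=0$ by $O(C_Bw_0)$. For small $w_0$, Proposition 4(a) supplies the hypothesis of Lemma 3, so the $Q_j$ remain bounded.

Beyond the last mixing zone, $\hat h_n(r)=h_n(e^{-d}r)$ with $|d|\le\mathcal D_0$. This proves the weighted bounds. They make both sequences precompact in $\mathcal X_N$. By (17), $\mathcal D_0\to0$, so $\hat h_n-h_n\to0$ in $L^1_{\rm loc}$ and therefore in $\mathcal X_N$. ∎

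### C. Growth of the seed

Consider the zone $0.3w_0\le x\le0.7w_0$ on $U_i$. Up to a dilation close to the identity, it carries exactly the reference values of $h$. It lies outside the seed and outside all zones with larger $i$.

By Proposition 4(b), for large $\omega$ its rays have $v\ge\lambda$ and $c|U_i|\le\rho(v)\le C|U_i|$. By (9) and $|U_i|\ge\omega\lambda$, they lie in $[4\lambda,\frac12]$ whenever $i\ge i_1$, where $i_1$ is independent of $n$. So Lemma 6 applies, and complete periods fill at least half of the zone.

Across one period, $\hat\phi$ varies by $O(\omega^{-1/2})$. In units of $s(U_i)$, each period therefore has
$$d\le C\omega^{-1/2},\qquad {\rm Var}\,\hat\theta\ge c\,\omega^{-2\eta}.$$
The bounds on $\hat\theta$ and $\hat\kappa$ do not depend on $\omega$.

Suppose that $R\ge c_1\omega^{-2\eta}|U_i|$ at the inner edge of the zone, for some fixed $c_1>0$. Apply Lemma 8 to each period, on the rectangle from $U_i$ to the first marginally trapped sphere of its outer ray. The error term in that lemma is $O(\omega^{2a\eta-1/4})=o(\omega^{-\eta})$. Summing (13) over the periods gives
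$$R\ge c_2\,\omega^{-2\eta}|U_i|$$
at the outer edge, provided $\omega$ is large depending on $c_1$. The constant $c_2$ does not depend on $c_1$, $i$ or $\omega$.

Choose $c_1:=c_2e^{-T}$. The conclusion for $i$ is then the hypothesis for $i-1$. By (15), the hypothesis holds for $i=i_*$ if $\omega$ is large. Fix such an $\omega$, and then $w_1$. Induction down to $i_1$, together with (13), gives
$$M(\hat h_n)\ge M_0:=\tfrac12c_2\,\omega^{-2\eta}e^{-i_1T},$$
independently of $n$. This proves part 2 of the theorem.

## V. The threshold

By Lemma 5, a subsequence of $h_n$ converges in $\mathcal X_N$ to some $h_*$. By Lemma 9, $\hat h_n$ has the same limit along this subsequence.

For each $\delta>0$, the estimates of Section III are uniform in $n$ on $-1\le u\le-\delta$. A further subsequence of the reference solutions converges there, and by uniqueness the limit is the development of $h_*$. This development therefore contains every cone $-1\le u<0$, and $\kappa\le K$ on all of them.

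At the centre, $\phi=q(-\ln(-t))$. The Ricci scalar $-2(d\phi/dt)^2$ is thus unbounded as $t\to0$, and the development ends at $u=0$. By Lemma 5, $r$ decreases by a bounded amount along all distant ingoing rays. By the Raychaudhuri equation, $r$ is concave in their affine parameter. Normalised to unit radial speed on $u=-1$, these rays therefore have uniformly bounded affine length. Future null infinity is incomplete, which proves part 3 and completes the proof of the theorem. ∎

To obtain a one-parameter family, pass to a subsequence $n_j$ along which both sequences are within $e^{-j}$ of $h_*$. Assign $h_{n_j}$ to $p=-1/j$, $\hat h_{n_j}$ to $p=1/j$, and $h_*$ to $p=0$. Interpolate between consecutive values with a fixed cutoff that is constant near its endpoints. The resulting curve is $C^\infty$ with values in $\mathcal X_N$, and its members are smooth for $p\ne0$. Along it, $M(-1/j)=0$ and $M(1/j)\ge M_0$, so no power law holds at $p_*=0$.

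The result has three limitations:

- The threshold data are $C^N$ for arbitrary $N$, but we have not made them $C^\infty$, and $M_0$ depends on $N$.
- We do not determine the outcome for the interpolating members of the family.
- The data are specially constructed. The theorem shows that the final Bondi mass does not obey type II scaling on the whole threshold, but it does not contradict scaling near the Choptuik solution.
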